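\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\Vect}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
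\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Local rigidity of rank one lattice actions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider ergodic linear actions of arithmetic lattices of real rank one on tori. We show that every nearby smooth action is smoothly conjugate to an affine one, apart from two explicit families of real hyperbolic examples, which can be deformed after passing to a subgroup of finite index. This gives locally rigid actions of complex hyperbolic lattices, Bianchi groups and cocompact lattices in $\SL_2(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated subgroup of $\GL_d(\Z)$, acting on the torus $\T^d=\R^d/\Z^d$. This action is \emph{locally rigid} if every nearby action by $C^\infty$ diffeomorphisms is conjugate to it by a $C^\infty$ diffeomorphism close to the identity. A cocycle $b\colon\Gamma\to\R^d$ defines an affine action $x\mapsto\gamma x+b(\gamma)$. So in general one asks whether all nearby actions are conjugate to affine ones. In that case we call $\Gamma$ \emph{affinely rigid} (see Definition~\ref{def:rigid}).

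For lattices of higher rank this question, a part of Zimmer's program, has been answered. After work of Lewis \cite{L}, Hurder \cite{Hu}, Katok--Lewis--Zimmer \cite{KL,KLZ} and Margulis--Qian \cite{MQ}, among others, Fisher and Margulis \cite{FM} proved local rigidity for all affine actions of lattices in semisimple groups whose simple factors have rank at least two. For Anosov actions there are also global results \cite{BRW}. The proofs depend on cocycle superrigidity, property (T), or abelian subgroups of higher rank.

Much less is known in rank one; see the survey \cite{F2}. An extension to $\Sp(n,1)$ and $F_4^{-20}$, which have property (T), was announced by Fisher and Hitchman \cite{FH}. For $\SO(n,1)$ and $\SU(n,1)$ there are rigidity theorems for certain actions on the sphere at infinity \cite{G,Y} and for certain isometric actions \cite{F1}. On the other hand, the action of $\SL_2(\Z)$ on $\T^2$ can be deformed \cite{Hu}, and so can some actions of lattices in $\SO(n,1)$ \cite{F3}. We know of no earlier local rigidity theorem for an ergodic linear action on a torus of a lattice in $\SO(n,1)$ or $\SU(n,1)$.

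\medskip
Here we settle the question for ergodic actions of arithmetic groups of rank one, up to finite index. Let $G\subset\GL_d(\R)$ be the group of real points of a semisimple $\Q$-group of real rank one, with symmetric space $X$. Let $\Gamma$ have finite index in $G\cap\GL_d(\Z)$ and act ergodically on $\T^d$. We call $\Gamma$ \emph{exceptional} if either $X$ is the hyperbolic plane and $\Gamma$ is not uniform, or the stabilizer in $G$ of some nontrivial character of $\T^d$ has a totally geodesic hypersurface of $X$ as an orbit. Both cases require $X$ to be a real hyperbolic space.

\medskip\noindent
{\bf Theorem \ref{th:main}}. {\it
\begin{enumerate}[{\rm(i)}]
\item If $\Gamma$ is not exceptional, then all its subgroups of finite index are affinely rigid.
\item If $\Gamma$ is exceptional, then some subgroup of finite index is not affinely rigid.
\end{enumerate}}

\noindent
In case (i) the linear action is locally rigid exactly when $H^1(\Gamma,\R^d)=0$, for instance when $-1\in\Gamma$. The perturbations need not preserve a measure, and the action need not contain an Anosov element. The same proof gives affinely rigid surface groups which are Zariski dense in $\Sp_4(\R)$ (see \S\,\ref{sec:unif}).

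The rigidity comes from a quantitative vanishing theorem for the first cohomology of $\Gamma$ with coefficients in trigonometric vector fields. In its statement $S$ is a suitable finite generating set, $\delta$ is the coboundary operator and $\|\cdot\|_r$ is the $C^r$ norm.

\medskip\noindent
{\bf Theorem \ref{th:van}}. {\it Suppose that $\Gamma$ is not exceptional. There is an exponent $\sigma$ such that, for every $N\ge2$ and every cochain $c$ on $S$ whose frequencies satisfy $0<|m|\le N$, there is a vector field $h$ with
$$\|h\|_r\le C_rN^\sigma\|c\|_r\quad(r\ge0),\qquad
\|c-\delta h\|_0\le CN^\sigma\|\delta c\|_0 .$$}

We prove this one orbit of characters at a time. This way of treating such cohomology groups is used in \cite{KK} for abelian groups and in \cite{KS} for affine Weyl groups. The first cohomology of an orbit module is classically related to ends of pairs of groups \cite{Sc}. Our main point is that the directions at infinity of $X$ in which a character grows form a \emph{connected} set, with polynomial bounds. This replaces the higher rank hypothesis. The passage to the nonlinear problem is a KAM iteration of the kind used by Damjanovi\'c and Katok \cite{DK} for $\Z^k$-actions; compare also the cohomological criterion of \cite{F1}.

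\smallskip
Section~\ref{sec:lat} fixes the notation, and \S\,\ref{sec:growth} describes the growth of characters on $X$. The vanishing theorem is formulated in \S\,\ref{sec:van} and proved in \S\,\ref{sec:prvan}. The two parts of Theorem~\ref{th:main} are proved in \S\,\ref{sec:kam} and \S\,\ref{sec:flex}. In \S\,\ref{sec:unif} we treat representations which need not extend to a Lie group, and \S\,\ref{sec:ex} contains examples. A Diophantine lemma is postponed to \S\,\ref{sec:dioph}.

\section{Rank one lattices}\label{sec:lat}

Put $V=\R^d$. Let $V^*$ be the space of row vectors, on which matrices act from the right, and let $M\subset V^*$ be the lattice of integer rows. We identify $M$ with the character group of $\T^d$.

Let $\Gamma$ be a group with a finite generating set $S$ and a homomorphism to $\GL_d(\Z)$. We use the same letter for an element of $\Gamma$ and for its matrix. An \emph{affine action} is an action $\alpha$ of $\Gamma$ on $\T^d$ in which each $\alpha(\gamma)$ is the matrix $\gamma$ followed by a translation.

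\begin{definition}\label{def:rigid}
The group $\Gamma$ is \emph{affinely rigid} if there is an integer $\ell$ with the following property. For every $\eta>0$ there is $\eps>0$ such that, if $\alpha$ is an affine action and $\rho\colon\Gamma\to\mathrm{Diff}^\infty(\T^d)$ is a homomorphism which is $\eps$-close to $\alpha$ on $S$ in the $C^\ell$ norm, then $\Phi^{-1}\rho\,\Phi$ is an affine action for some $C^\infty$ diffeomorphism $\Phi$ which is $\eta$-close to the identity in the $C^1$ norm.
\end{definition}

This property does not depend on $S$.

Now let $G\subset\GL_d(\R)$ be the group of real points of a semisimple algebraic $\Q$-subgroup of $\GL_d$, and assume that $G$ has real rank one. It may be disconnected and may have compact factors. Let $\Gamma$ be a subgroup of finite index in $G\cap\GL_d(\Z)$. It is a lattice in $G$ by \cite{BHC}. We assume that $\Gamma$ is ergodic on $\T^d$, that is,
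\begin{equation}\label{eq:erg}
\text{every nonzero $m\in M$ has an infinite $\Gamma$-orbit.}
\end{equation}

By \cite{Mo} there is an inner product on $V$ for which $G$ is stable under transposition. Such inner products form a semialgebraic set defined over $\Q$, so we may choose one with algebraic coefficients. We write $|\cdot|$ for the resulting norms on $V$ and $V^*$. Let $K$ be the group of orthogonal elements of $G$, and $\gp$ the space of symmetric elements of its Lie algebra. Put $X=G/K$, with base point $o$ and $T_oX=\gp$. We define the metric by a rational multiple of $\operatorname{tr}(\xi^2)$, chosen so that the curvature lies in $[-a^2,-1]$ for some $a$.

We identify $\partial X$ with the unit sphere of $\gp$. We write $x(t,\xi)=e^{t\xi}o$, and $B(R)$ for the closed ball of radius $R$ about $o$. For $u\in V^*$ and $x=go$ put $|u|_x=|ug|$. Then
\begin{equation}\label{eq:norm}
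|u|_{\gamma x}=|u\gamma|_x\quad(\gamma\in\Gamma),\qquad
|u|_y\le Ce^{C\dist(x,y)}|u|_x .
\end{equation}
Throughout, $C$ denotes positive constants which depend only on $\Gamma$ and on fixed choices. Further dependence is shown by a subscript.

\begin{definition}
A nonzero $m\in M$ is a \emph{wall character} if some orbit in $X$ of its stabilizer $G_m$ is a totally geodesic hypersurface. The group $\Gamma$ is \emph{exceptional} if there is a wall character, or if $\dim X=2$ and $\Gamma$ is not uniform.
\end{definition}

\begin{theorem}\label{th:main}
\begin{enumerate}[{\rm(i)}]
\item If $\Gamma$ is not exceptional, then all its subgroups of finite index are affinely rigid.
\item If $\Gamma$ is exceptional, then some subgroup of finite index is not affinely rigid.
\end{enumerate}
\end{theorem}

Among the rank one symmetric spaces of noncompact type, only the real hyperbolic spaces contain totally geodesic hypersurfaces. For all the others we are therefore in case (i).

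\begin{corollary}\label{cor:main}
Suppose that $\Gamma$ is not exceptional. Then its linear action on $\T^d$ is locally rigid if and only if $H^1(\Gamma,V)=0$.
\end{corollary}

We shall use the following standard facts. The limit set of $\Gamma$ is $\partial X$. In the limit set of a nonelementary discrete group, the attracting points of loxodromic elements are dense. By \cite{GR} there is a locally finite $\Gamma$-invariant family of open horoballs with disjoint closures whose complement $X_0$ has compact quotient by $\Gamma$. The family is empty if $\Gamma$ is uniform. By shrinking the horoballs we can make $X_0$ contain any given set whose image in $\Gamma\backslash X$ is relatively compact.

\section{Growth of characters}\label{sec:growth}

Let $V_0^*$ be the common kernel of $\gp$ in $V^*$. Both $V_0^*$ and its orthogonal complement are $G$-invariant, and $G$ acts isometrically on $V_0^*$. Let $u'$ denote the component of $u$ orthogonal to $V_0^*$. By \eqref{eq:erg} we have $m'\ne0$ for every nonzero $m\in M$.

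For $\xi\in\partial X$, let $E_\xi$ be the space of those $u\in V^*$ for which $|u|_x$ is bounded along a ray ending at $\xi$. By \eqref{eq:norm} the choice of the ray does not matter, and $E_{\gamma\xi}=E_\xi\gamma^{-1}$. Put
$$\phi_u(\xi)=\dist(u,E_\xi),\qquad Z_u=\{\xi\in\partial X\,;\,\phi_u(\xi)=0\}.$$
Then
\begin{equation}\label{eq:equiv}
\phi_u(\gamma\xi)\ge\|\gamma\|^{-1}\phi_{u\gamma}(\xi).
\end{equation}

The space $E_\xi$ is the sum of the eigenspaces of the symmetric operator $\xi$ with eigenvalue $\le0$. Since $X$ has rank one, $K$ is transitive on $\partial X$, and the eigenvalues do not depend on $\xi$. So there is a polynomial $p$ such that $p(\xi)$ is the orthogonal projection onto $E_\xi^\perp$ for all $\xi$, and $\phi_u(\xi)=|u\,p(\xi)|$. If $\lambda$ is the least positive eigenvalue, we get
\begin{gather}
|u|_{x(t,\xi)}\ge e^{\lambda t}\phi_u(\xi)\qquad(t\ge0),\label{eq:grow}\\
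|\phi_u(\xi)-\phi_u(\eta)|\le C|u|\,|\xi-\eta|.\label{eq:lip}
\end{gather}
Note that $\phi_u=\phi_{u'}\le|u'|$. If $\phi_u(\xi)=\phi_u(-\xi)=0$, then $u\xi=0$. Hence $Z_u\ne\partial X$ when $u'\ne0$.

The next lemma rests on the convexity of norm functions, as in \cite{KN}.

\begin{lemma}\label{lem:zero}
Suppose that $u'\ne0$ and that $Z_u$ has at least two points. Then the minimum set $Y$ of $x\mapsto|u|_x$ is an orbit of $G_u$ and a proper complete totally geodesic submanifold of $X$, and $Z_u=\partial Y$.
\end{lemma}

\begin{proof}
Put $f(x)=|u|_x^2$. On a geodesic $t\mapsto ge^{t\xi}o$ it has the form $\sum_ja_je^{2\lambda_jt}$ with $a_j\ge0$. Thus $f$ is convex. If $f$ is bounded on this geodesic, or constant on a segment of it, then $ug\xi=0$. In that case the transvections $ge^{t\xi}g^{-1}$ along the geodesic fix $u$.

Let $I$ be the geodesic joining two points of $Z_u$. Then $f$ is bounded on $I$, so it is invariant under the transvections $a_t$ along $I$. Let $y\in X$. By convexity $f\le f(y)$ on the segment $[a_{-t}y,a_ty]$, and these segments converge to $I$ as $t\to\infty$. Therefore $I\subset Y$.

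The set $Y$ is convex. By the first paragraph it contains the whole geodesic through any two of its points, and the transvections along that geodesic lie in $G_u$. So $Y$ is an orbit of $G_u$ and is totally geodesic. We have shown that $Z_u\subset\partial Y$, and the reverse inclusion is clear. Finally $Y\ne X$ because $Z_u\ne\partial X$.
\end{proof}

Seen from a point of $Y$, the set $\partial Y$ is a great subsphere of $\partial X$. Its complement is connected unless $Y$ is a hypersurface. Consequently, for nonzero $m\in M$,
\begin{equation}\label{eq:conn}
\text{$\partial X\setminus Z_m$ is connected unless $m$ is a wall character.}
\end{equation}

The function $\phi_u^2$ is a polynomial on the sphere $\partial X$, so it has finitely many critical values. For $u'\ne0$ let $\omega(u)$ be the least positive one. Since the maximum is a critical value, $\omega(u)\le|u'|^2$. The following bound plays the role of Katznelson's lemma \cite{Ka}. Its proof is in \S\,\ref{sec:dioph}.

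\begin{lemma}\label{lem:dioph}
There is $\kappa>0$ such that $\omega(m)\ge C^{-1}|m|^{-2\kappa}$ for all nonzero $m\in M$.
\end{lemma}

\begin{prop}\label{prop:growth}
Suppose that there is no wall character. Then there are a finite set $\Xi\subset\partial X$, whose rays from $o$ have relatively compact image in $\Gamma\backslash X$, and a map $m\mapsto\xi(m)$ from $M\setminus\{0\}$ to $\Xi$, with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $|u|_{x(t,\xi)}\ge C^{-1}e^{\lambda t}\phi_u(\xi)$ for all $u\in V^*$, $\xi\in\partial X$ and $t\ge0$.
\item $|m|_{x(t,\xi(m))}\ge C^{-1}|m|$ for all $t\ge0$.
\item For $s\in\Gamma$, the points $\xi(m)$ and $s\,\xi(ms)$ are joined by a path in $\partial X$ on which $\phi_m\ge C_s^{-1}|m|^{-\kappa}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is \eqref{eq:grow}. The attracting points of loxodromic elements of $\Gamma$ are dense in $\partial X$, and their rays have relatively compact image. The unit sphere of $(V_0^*)^\perp$ is compact. Hence there are a finite set $\Xi$ of such points and $0<\eps_0\le1$ with $\max_{\xi\in\Xi}\phi_u(\xi)\ge\eps_0|u'|$ for all $u$. Let $\xi(m)$ be a point where this maximum is attained for $u=m$. On the corresponding ray,
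$$|m|_x^2=|m-m'|^2+|m'|_x^2\ge\eps_0^2|m|^2,$$
which gives (ii).

By \eqref{eq:equiv}, the value of $\phi_m$ at each of the two points in (iii) is at least $C_s^{-1}|m'|$, where we may take $C_s>1$. So both points lie in $\{\phi_m^2\ge\eps\}$ with $\eps=C_s^{-2}\omega(m)$. The interval $(0,\eps]$ contains no critical value of $\phi_m^2$. The gradient flow therefore retracts $\partial X\setminus Z_m$ onto $\{\phi_m^2\ge\eps\}$, and the latter set is path connected by \eqref{eq:conn}. Now (iii) follows from Lemma~\ref{lem:dioph}.
\end{proof}

We end this section with a uniqueness statement for conjugacies. It holds whether or not $\Gamma$ is exceptional.

\begin{lemma}\label{lem:uniq}
Let $\Delta\subset\Gamma$ be a subgroup. Assume that the attracting points of its loxodromic elements do not all lie in the boundary of one proper totally geodesic submanifold of $X$. Let $H=\id+h$ with $h\in C^\infty(\T^d,V)$, and suppose that for each $\gamma\in\Delta$ there is an affine map $\beta_\gamma$ with $H\circ\gamma=\beta_\gamma\circ H$. Then $h$ is constant.
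\end{lemma}

\begin{proof}
The linear part of $\beta_\gamma$ is $\gamma$, so $h(x)-\gamma h(\gamma^{-1}x)$ is constant. Thus $\hat h(m)=\gamma^k\hat h(m\gamma^k)$ for all $m\ne0$ and all $k$. Given $m$, Lemma~\ref{lem:zero} provides a loxodromic $\gamma\in\Delta$ whose attracting point is not in $Z_m$. By \eqref{eq:norm} and \eqref{eq:grow}, $|m\gamma^k|$ grows exponentially with $k$. Since $\hat h$ decreases faster than any power, $\hat h(m)=0$.
\end{proof}

\section{Vanishing of the first cohomology}\label{sec:van}

From here to the end of \S\,\ref{sec:kam} we assume that $\Gamma$ is not exceptional.

Choose $X_0$ so that it contains the rays from $o$ to the points of $\Xi$. Let $\pi\colon X\to X_0$ be the retraction which moves a point of a horoball directly away from its center until it reaches the horosphere. Then $\dist(x,\pi(x))=\dist(x,X_0)$. Hence $\pi(B(R))\subset B(2R)$, and the lower curvature bound shows that $\pi$ is $e^{aR}$-Lipschitz on $B(R)$. As a retract of $X$, the space $X_0$ is contractible.

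Let $U\ni o$ be a bounded connected open subset of $X_0$ with $\Gamma U=X_0$, and put
$$S=\{s\in\Gamma\,;\,U\cap sU\ne\emptyset\}.$$
This set is finite and symmetric, and it contains the identity $1$. Since $X_0$ is simply connected, Macbeath's theorem \cite[Theorem I.8.10]{BH} shows that $\Gamma$ is presented by the generators $S$ and the relations $s\cdot t=st$, where $s,t,st\in S$.

Let $\alpha$ be an affine action. It makes $\Vect=C^\infty(\T^d,V)$ a $\Gamma$-module by
$$(g\cdot h)(x)=g\,h(\alpha(g)^{-1}x).$$
For each $m\in M$ there is a complex number $\zeta$ of modulus one, independent of $h$, such that
\begin{equation}\label{eq:four}
\widehat{g\cdot h}(m)=\zeta\,g\,\hat h(mg).
\end{equation}
By a \emph{cochain} we mean a map $c\colon S\to\Vect$ with $c(1)=0$. We set
$$\delta h(s)=h-s\cdot h,\qquad
\delta c(s,t)=c(s)+s\cdot c(t)-c(st)\quad(s,t,st\in S).$$
The norms $\|c\|_r$ and $\|\delta c\|_r$ are the maxima of the $C^r$ norms of the values. All constants below are independent of $\alpha$.

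\begin{theorem}\label{th:van}
There is $\sigma>0$ with the following property. Let $N\ge2$, and let $c$ be a cochain whose Fourier coefficients vanish unless $0<|m|\le N$. Then there is $h\in\Vect$ such that
$$\|h\|_r\le C_rN^\sigma\|c\|_r\quad(r\ge0),\qquad
\|c-\delta h\|_0\le CN^\sigma\|\delta c\|_0 .$$
\end{theorem}

The iteration in \S\,\ref{sec:kam} needs the following consequence.

\begin{corollary}\label{cor:van}
There is an integer $\sigma\ge d$ such that, for every $N\ge2$ and every cochain $c$, there are $h\in\Vect$ and a cocycle $b\colon\Gamma\to V$ with $\max_{s\in S}|b(s)|\le C\|c\|_0$ and
\begin{align*}
\|h\|_r&\le C_rN^\sigma\|c\|_r&&(r\ge0),\\
\|c-\delta h-b\|_0&\le CN^\sigma\|\delta c\|_0+C_rN^{\sigma-r}\|c\|_r&&(r>d).
\end{align*}
\end{corollary}

\begin{proof}
Write $c=\bar c+c^-+c^+$, according to the frequencies $m=0$, $0<|m|\le N$ and $|m|>N$. Then $\|c^-\|_r\le C_rN^d\|c\|_r$, and $\|c^+\|_0\le C_rN^{d-r}\|c\|_r$ for $r>d$. Since $\delta\bar c$ is the mean of $\delta c$, we have $\|\delta\bar c\|_0\le\|\delta c\|_0$ and $\|\delta c^-\|_0\le2\|\delta c\|_0+C\|c^+\|_0$.

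The constant cochains form a finite-dimensional space. By the presentation of $\Gamma$, the kernel of $\delta$ on it is the space of cocycles $\Gamma\to V$. Let $b$ be the orthogonal projection of $\bar c$ to this kernel. Then $\|\bar c-b\|_0\le C\|\delta\bar c\|_0$. It remains to apply Theorem~\ref{th:van} to $c^-$ and to enlarge $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{th:van}}\label{sec:prvan}

\subsection{Closed chains}
For each $s\in S$ fix a piecewise smooth path $p_s$ from $o$ to $so$ whose first half lies in $U$ and whose second half lies in $sU$. Fix $D\ge1$ such that $U$ and all the $p_s$ lie in $B(D)$.

Let $0<\nu<1$. We call $g\in\Gamma$ a \emph{label} of $x\in X_0$ if $gU$ contains all points of $X_0$ within distance $\nu$ of $x$. We take $\nu$ so small that every point of $X_0$ has a label, that $1$ labels all points of the first half of each $p_s$, and that $s$ labels all points of the second half. If $g$ labels $x$, then $\dist(x,go)\le D$, and $\gamma g$ labels $\gamma x$ for $\gamma\in\Gamma$. If $g$ and $g'$ label two points at distance at most $\nu$, then $g^{-1}g'\in S$.

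For $R\ge1$ put $\mu(R)=\nu e^{-aR}/2$. An \emph{$R$-chain} $P$ with $k$ steps is a sequence $x_0,\dots,x_k$ in $X_0\cap B(R)$ with $\dist(x_i,x_{i+1})\le\mu(R)$, together with labels $g_0,\dots,g_k$. It is \emph{closed} if $x_k=x_0$ and $g_k=g_0$. For a cochain $c$ we put
$$c(g,g')=g\cdot c(g^{-1}g'),\qquad c(P)=\sum_{i=0}^{k-1}c(g_i,g_{i+1}).$$
Whenever the three terms on the left are defined, we have
\begin{equation}\label{eq:tri}
c(g,g')+c(g',g'')-c(g,g'')=g\cdot\delta c(g^{-1}g',g'^{-1}g'').
\end{equation}

\begin{lemma}\label{lem:fill}
If $P$ is a closed $R$-chain with $k$ steps, then
$$\|c(P)\|_0\le k\,e^{CR}\|\delta c\|_0 .$$
\end{lemma}

\begin{proof}
Put $J=\lceil R/\mu(R)\rceil$. For $0\le j\le J$ let $z_{ij}$ be the point at the fraction $j/J$ of the geodesic segment $[o,x_i]$. By convexity of the metric, the four points $z_{ij}$, $z_{i+1,j}$, $z_{i,j+1}$, $z_{i+1,j+1}$ are within $2\mu(R)$ of each other. Their images under $\pi$ are then within $\nu$ of each other. Choose labels $g_{ij}$ of $\pi(z_{ij})$ with $g_{i0}=1$, $g_{iJ}=g_i$ and $g_{kj}=g_{0j}$. We have $g_{ij}o\in B(2R+D)$, so $\|g_{ij}\|\le e^{CR}$ by \eqref{eq:norm}.

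Two applications of \eqref{eq:tri} show that
$$c(g_{ij},g_{i,j+1})+c(g_{i,j+1},g_{i+1,j+1})-c(g_{ij},g_{i+1,j})-c(g_{i+1,j},g_{i+1,j+1})$$
has norm at most $2e^{CR}\|\delta c\|_0$. The sum of these expressions over $0\le i<k$ and $0\le j<J$ is $c(P)$, and $J\le e^{CR}$.
\end{proof}

\subsection{Paths on large spheres}
Let $\Sigma_T$ be the sphere of radius $T$ about $o$.

\begin{lemma}\label{lem:caps}
Let $T\ge1$, and let $q$ be a path in $\Sigma_T$ whose endpoints are within distance $D$ of $X_0$. Then there is a path $q'$ in $\Sigma_T$ with the same endpoints which stays within distance $D$ of $X_0$, and each of whose points makes an angle at most $Ce^{-T/2}$ at $o$ with some point of $q$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is not uniform, so that $\dim X\ge3$. The points at distance more than $D$ from $X_0$ form open horoballs with disjoint closures. Finitely many of them meet $\Sigma_T$. Let $\mathcal H$ be one of these, with center $\eta$. Write $\mathcal H=\{\beta<-t_0\}$, where $\beta$ is the Busemann function of $\eta$ with $\beta(o)=0$. Then $0<t_0<T$.

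At a critical point of $\beta|_{\Sigma_T}$ the gradient of $\beta$ is radial. So the only critical points are $x(T,\pm\eta)$, with values $\mp T$. Hence $\partial\mathcal H\cap\Sigma_T$ is a retract of the complement of two points in $\Sigma_T$. Since $\dim\Sigma_T\ge2$, it is path connected.

Let $x\in\overline{\mathcal H}\cap\Sigma_T$, and let $\theta$ be the angle at $o$ between $x$ and $\eta$. Comparison with curvature $-1$ gives
$$1\ge e^{\beta(x)}\ge\cosh T-\sinh T\cos\theta\ge(1-\cos\theta)\sinh T .$$
Therefore $\theta\le Ce^{-T/2}$.

Now treat in turn each horoball $\mathcal H$ met by the path. Replace the part of the path between its first and last points in $\overline{\mathcal H}$ by a path in $\partial\mathcal H\cap\Sigma_T$. The new part does not meet the closure of any other horoball. The resulting path is the required $q'$.
\end{proof}

\begin{lemma}\label{lem:join}
For every $L\ge1$ there is $\kappa_1\ge2$ with the following property. Let $N\ge2$, $T=\kappa_1\log N$, $s\in S$, and let $m\in M$ satisfy $0<|m|\le LN$. Then the points
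$$y_1=s\,x(T,\xi(ms))\quad\text{and}\quad y_0=x(T,\xi(m))$$
are joined by a path in $X_0\cap B(T+2D)$ on which $|m|_x>LN$.
\end{lemma}

\begin{proof}
Both points lie in $X_0$. Put $\xi_1=s\,\xi(ms)$. The rays to $\xi_1$ from $o$ and from $so$ are asymptotic, so $\dist(y_1,x(T,\xi_1))\le\dist(so,o)\le D$.

By Proposition~\ref{prop:growth}\,(iii) there is a path from $\xi_1$ to $\xi(m)$ in $\partial X$ on which $\phi_m\ge C_L^{-1}N^{-\kappa}$. Apply Lemma~\ref{lem:caps} to the corresponding path in $\Sigma_T$. By \eqref{eq:lip}, the directions $\xi$ of the points of the new path $q'$ satisfy
$$\phi_m(\xi)\ge C_L^{-1}N^{-\kappa}-CLN^{1-\kappa_1/2}\ge\tfrac12C_L^{-1}N^{-\kappa},$$
provided that $\kappa_1$ is large.

Precede $q'$ by the geodesic segment from $y_1$ to $x(T,\xi_1)$, and then apply $\pi$. This gives a path in $X_0$ from $y_1$ to $y_0$ which stays within distance $2D$ of $q'$. By Proposition~\ref{prop:growth}\,(i) and \eqref{eq:norm}, we have $|m|_x\ge C_L^{-1}N^{\lambda\kappa_1-\kappa}$ on it, with a new constant independent of $\kappa_1$. For large $\kappa_1$ this exceeds $LN$ for all $N\ge2$.
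\end{proof}

\subsection{Construction of $h$}
Let $c$ and $N$ be as in Theorem~\ref{th:van}. If $g$ labels $x$, then $|mg|\ge C^{-1}|m|_x$ by \eqref{eq:norm}. Using this and Proposition~\ref{prop:growth}\,(ii), we fix $L\ge1$, independent of $N$, such that:
\begin{enumerate}[{\rm(a)}]
\item if $g$ labels $x$ and $|m|_x>LN$, then $|mg|>N$;
\item if $|m|>LN$, $s\in S$, and $g$ labels a point of the ray from $o$ to $\xi(ms)$, then $|msg|>N$.
\end{enumerate}
Take $T$ from Lemma~\ref{lem:join} and put $R=T+2D$. We write $N^{O(1)}$ for a power of $N$ whose exponent does not depend on $N$, $m$, $r$, $c$ or $\alpha$. Thus $e^{CR}\le N^{O(1)}$.

For each nonzero $m\in M$, subdivide the segment $[o,x(T,\xi(m))]$ into an $R$-chain $P(m)$ with at most $N^{O(1)}$ steps and with first label $1$. Define $h$ by
$$\hat h(0)=0,\qquad\hat h(m)=\widehat{c(P(m))}(m).$$
By \eqref{eq:four} and (b), $\hat h(m)=0$ for $|m|>LN$. Every label $g$ of $P(m)$ satisfies $|m|\le C|mg|$ and $\|g\|\le N^{O(1)}$. Hence \eqref{eq:four} gives
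$$|m|^r|\hat h(m)|\le C_rN^{O(1)}\|c\|_r .$$
Summing over $|m|\le LN$, we obtain the first estimate of the theorem.

Now fix $s\in S$ and put $F=c(s)-h+s\cdot h$. By (b) we have $\hat F(m)=0$ unless $0<|m|\le LN$. For such an $m$, \eqref{eq:four} shows that $\hat F(m)$ is the $m$-th Fourier coefficient of
\begin{equation}\label{eq:err}
c(s)+c(sP(ms))-c(P(m)).
\end{equation}
We complete these terms to a closed $R$-chain made of four pieces.

The first piece is a subdivision of $p_s$, labelled by $1$ on the first half and by $s$ on the second. The value of $c$ on it is $c(s)$. The second piece is $sP(ms)$, which ends at $y_1$.

The third piece $Q$ goes from $y_1$ to $y_0$. We take a shortest sequence of points on the path of Lemma~\ref{lem:join} with steps of length at most $\mu(R)$. We label it arbitrarily, keeping the labels already given to $y_1$ and $y_0$. By minimality, nonconsecutive points are more than $\mu(R)$ apart. Comparing volumes in $B(R+1)$, we see that $Q$ has at most $N^{O(1)}$ steps. By (a) and \eqref{eq:four}, the $m$-th coefficient of $c(Q)$ is zero.

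The last piece is $P(m)$ reversed. By \eqref{eq:tri} with $g''=g$, the value of $c$ on it differs from $-c(P(m))$ by at most $N^{O(1)}\|\delta c\|_0$.

The closed chain has at most $N^{O(1)}$ steps. Lemma~\ref{lem:fill} therefore bounds the $m$-th coefficient of \eqref{eq:err} by $N^{O(1)}\|\delta c\|_0$. Summing over $m$ gives $\|F\|_0\le N^{O(1)}\|\delta c\|_0$. Finally we replace $h$ by its real part, which preserves both estimates. This proves Theorem~\ref{th:van}.

\section{Proof of Theorem \ref{th:main} (i)}\label{sec:kam}

A subgroup of finite index in $\Gamma$ again satisfies \eqref{eq:erg} and is not exceptional. So it suffices to show that $\Gamma$ is affinely rigid.

We use the following standard inequalities (see \cite[Part II, \S\,2]{Ha}). For $0\le j\le r$ we have $\|f\|_j\le C_r\|f\|_0^{1-j/r}\|f\|_r^{j/r}$. For $f,g$ in a $C^1$-bounded subset of $\Vect$ we have $\|f\circ(\id+g)\|_r\le C_r(1+\|f\|_r+\|g\|_r)$. If $\|h\|_1\le1/2$, then $\id+h$ is a diffeomorphism and $\|(\id+h)^{-1}-\id\|_r\le C_r(1+\|h\|_r)$.

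An action $\rho$ near an affine action $\alpha$ can be written on $S$ as $\rho(s)=(\id+c(s))\circ\alpha(s)$ with a small cochain $c$. We call $c$ the \emph{error} of $\rho$ with respect to $\alpha$. Let $\sigma$ be as in Corollary~\ref{cor:van}.

\begin{lemma}\label{lem:step}
There is $\eps_1>0$ with the following property. Suppose that $N\ge2$ and $N^\sigma\|c\|_1\le\eps_1$, and let $h$ and $b$ be given by Corollary~\ref{cor:van}. Then $H=\id+h$ is a diffeomorphism, and the error $\tilde c$ of $H^{-1}\rho H$ with respect to the affine action $\alpha+b$ satisfies
\begin{align}
\|\tilde c\|_0&\le CN^{2\sigma}\|c\|_1\|c\|_0+C_rN^{\sigma-r}\|c\|_r&&(r>d),\label{eq:low}\\
1+\|\tilde c\|_r&\le C_rN^\sigma(1+\|c\|_r)&&(r\ge0).\label{eq:high}
\end{align}
\end{lemma}

\begin{proof}
We have $\alpha(s)\circ(\id+f)=(\id+s\cdot f)\circ\alpha(s)$ for $f\in\Vect$. Since $c$ is small, the relation $\rho(st)=\rho(s)\rho(t)$ becomes
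$$c(st)=s\cdot c(t)+c(s)\circ(\id+s\cdot c(t)).$$
Hence $\|\delta c\|_0\le C\|c\|_1\|c\|_0$.

For small $\eps_1$ we have $\|h\|_1\le1/2$. The error $c'$ of $H^{-1}\rho H$ with respect to $\alpha$ is given by
\begin{equation}\label{eq:conj}
(\id+h)\circ(\id+c'(s))=(\id+c(s))\circ(\id+s\cdot h).
\end{equation}
It follows that $\|c'\|_0\le\|c\|_0+C\|h\|_0$ and
$$c'(s)=c(s)-\delta h(s)+\bigl[c(s)\circ(\id+s\cdot h)-c(s)\bigr]-\bigl[h\circ(\id+c'(s))-h\bigr].$$
The two brackets are bounded by $C\|c\|_1\|h\|_0$ and $\|h\|_1\|c'\|_0$, hence by $CN^{2\sigma}\|c\|_1\|c\|_0$. Moreover $\tilde c(s)(x)=c'(s)(x-b(s))-b(s)$, so $\|\tilde c\|_r=\|c'-b\|_r$. Now \eqref{eq:low} follows from Corollary~\ref{cor:van}. The estimate \eqref{eq:high} follows from \eqref{eq:conj} and the inequalities for compositions and inverses.
\end{proof}

Put $\tau=\sigma+1$ and $\ell=8\tau$. Let $N_0$ be large and $N_{k+1}=N_k^{4/3}$. Suppose that the error $c_0$ of $\rho_0=\rho$ with respect to $\alpha_0=\alpha$ satisfies $\|c_0\|_\ell\le N_0^{-3\tau}$. We apply Lemma~\ref{lem:step} repeatedly, with $N=N_k$ at the $k$-th step. This produces $h_k$ and $b_k$, and the next $\rho_{k+1}$, $\alpha_{k+1}$ and $c_{k+1}$. We claim that every step is possible and that
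\begin{equation}\label{eq:ind}
\|c_k\|_0\le N_k^{-3\tau},\qquad1+\|c_k\|_\ell\le N_k^{3\tau}.
\end{equation}
Assume \eqref{eq:ind} for $k$. Interpolation gives $\|c_k\|_1\le CN_k^{1-3\tau}$. So the lemma applies, and $\|h_k\|_1\le CN_k^{-2\tau}$. By \eqref{eq:low} and \eqref{eq:high} with $r=\ell$,
$$\|c_{k+1}\|_0\le CN_k^{-4\tau-1},\qquad1+\|c_{k+1}\|_\ell\le CN_k^{4\tau-1}.$$
If $N_0\ge C$, this implies \eqref{eq:ind} for $k+1$.

Next let $r$ be arbitrary. As soon as $N_k\ge C_r$, \eqref{eq:high} shows that $N_k^{-3\tau}(1+\|c_k\|_r)$ does not increase with $k$. So this sequence is bounded. Given $j\ge1$, we interpolate with $r=6\tau j$ and find
$$\|c_k\|_j=O(N_k^{1-3\tau}),\qquad\|h_k\|_j=O(N_k^{-2\tau})\qquad(k\to\infty).$$
Thus $\sum_k\|h_k\|_j<\infty$ for every $j$. By the chain rule the maps
$$\Phi_k=(\id+h_0)\circ\dots\circ(\id+h_{k-1})$$
are bounded in every $C^j$. They converge uniformly, and hence in $C^\infty$, to a map $\Phi$. We have $\|\Phi-\id\|_1\le CN_0^{-2\tau}$. So $\Phi$ is a diffeomorphism, and it is as close to the identity as we wish if $N_0$ is large.

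Since $\sum_kb_k$ converges, the actions $\alpha_k$ converge to an affine action $\alpha_\infty$. Passing to the limit in $\rho\,\Phi_k=\Phi_k\rho_k$ gives $\Phi^{-1}\rho\,\Phi=\alpha_\infty$. This proves Theorem~\ref{th:main}\,(i).

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An affine action near the linear one is given by a small cocycle $b\colon\Gamma\to V$. It is conjugate to the linear action by a small translation exactly when $b$ is a coboundary. Together with Theorem~\ref{th:main}\,(i), this gives local rigidity when $H^1(\Gamma,V)=0$. Conversely, Lemma~\ref{lem:uniq} shows that a conjugacy near the identity between the linear action and an affine one must be a translation.
\end{proof}

\begin{remark}
The integer $\ell$ depends on $\Gamma$. We make no claim about perturbations which are small only in the $C^1$ norm.
\end{remark}

\section{Proof of Theorem \ref{th:main} (ii)}\label{sec:flex}

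Let $\Gamma$ be exceptional. We shall construct a subgroup $\Gamma'$ of finite index and a smooth family of actions $\rho_\eps$ of $\Gamma'$ such that $\rho_0$ is the linear action, while for small $\eps\ne0$ no diffeomorphism homotopic to the identity conjugates $\rho_\eps$ to an affine action. We use the diffeomorphisms
$$\theta_\eps(x)=x+\eps\sin(2\pi\,mx)\,w,$$
where $m\in M$ and $w\in V$ are nonzero.

\subsection{Nonuniform lattices of the hyperbolic plane}
Here $\Gamma$ has a free subgroup $\Gamma'$ of finite index with a basis $\gamma_1,\dots,\gamma_k$, where $k\ge3$. Take any $m$ and $w$. Put $\rho_\eps(\gamma_k)=\theta_\eps\circ\gamma_k$, and let the other generators act linearly. Apply Lemma~\ref{lem:uniq} to the nonelementary group $\langle\gamma_1,\gamma_2\rangle$. It shows that a conjugacy as above is a translation. This is impossible, since $\rho_\eps(\gamma_k)$ is not affine.

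\subsection{Wall characters}
We may now assume that $\Gamma$ is uniform or $\dim X\ge3$, and that $m$ is a wall character. We use bending, as in \cite{JM,F3}, and a congruence argument in the manner of \cite{Mi}.

By Lemma~\ref{lem:zero}, the minimum set $Y$ of $|m|_x$ is a totally geodesic hypersurface and an orbit of $G_m$. Let $n_0$ be the minimum value. For $y\in Y$, let $w\in V$ be dual to $m$ under the inner product at $y$. The group $G_m$ is generated by elements fixing $y$ and by transvections along geodesics of $Y$ through $y$. The former are orthogonal and the latter are symmetric for this inner product. Hence $G_m$ fixes $w$, and $\Gamma_m=\Gamma\cap G_m$ commutes with $\theta_\eps$.

If $\gamma Y$ meets a given compact set, then the integer vector $m\gamma^{-1}$ is bounded, so $\gamma$ lies in one of finitely many cosets of $\Gamma_m$. Thus the translates of $Y$ are locally finite, and $\Gamma_m$ acts cocompactly on $Y\cap X_0$. A ray in $Y$ returns to $X_0$ at arbitrarily large times unless it ends at the center of one of the horoballs. These centers are countable, and there are none if $\dim Y=1$. Therefore the limit set of $\Gamma_m$ is $\partial Y$. The attracting points of any subgroup of finite index in $\Gamma_m$ are then dense in $\partial Y$; this includes the case where $Y$ is a line.

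Suppose that $\gamma\in\Gamma$ is congruent to $1$ modulo an integer $q$ and that $Y\cap\gamma Y\ne\emptyset$. This intersection contains a point $x\in X_0$, because in the nonuniform case it contains a complete geodesic. The integer vector $(m-m\gamma^{-1})/q$ has norm at most $2n_0/q$ at $x$. On the other hand, the norms of nonzero integer vectors are bounded below on $X_0$, by cocompactness. So for large $q$ we get $\gamma\in\Gamma_m$.

Hence the distinct translates of $Y$ under this congruence subgroup are disjoint, and their dual graph is a tree. Let $\Gamma'$ be the subgroup, of index at most two in the congruence subgroup, which preserves the bipartition of that tree. The stabilizer of $Y$ in $\Gamma'$ fixes $m$ and preserves each side of $Y$.

We call the $\Gamma'$-translates of $Y$ \emph{walls}, and the components of their complement \emph{chambers}. Let $\Omega_1$ and $\Omega_2$ be the two chambers adjacent to $Y$, and let $\Delta_i\subset\Gamma'$ be the stabilizer of $\Omega_i$. Every open half-space meets a wall, since the limit set of $\Gamma'$ is $\partial X$. So each $\Omega_i$ is bounded by at least two walls, and $\Delta_i$ contains their stabilizers. Consequently $\Delta_1$ and $\Delta_2$ satisfy the hypothesis of Lemma~\ref{lem:uniq}.

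For $g\in\Gamma'$, attach the diffeomorphism $g\theta_\eps g^{-1}$ to the crossing of $gY$ from $g\Omega_1$ to $g\Omega_2$, and attach its inverse to the opposite crossing. This is well defined. For $\gamma\in\Gamma'$ put
$$\rho_\eps(\gamma)=\vartheta_1\circ\dots\circ\vartheta_k\circ\gamma,$$
where $\vartheta_1,\dots,\vartheta_k$ are attached to the successive crossings on the way from $\Omega_1$ to $\gamma\Omega_1$. Since the chambers are the vertices of a tree, $\rho_\eps$ is a homomorphism. We have $\rho_\eps(\gamma)=\gamma$ on $\Delta_1$, and $\rho_\eps(\gamma)=\theta_\eps\gamma\theta_\eps^{-1}$ on $\Delta_2$.

Suppose that $H\rho_\eps H^{-1}$ is affine, with $H$ homotopic to the identity. By Lemma~\ref{lem:uniq} for $\Delta_1$, the map $H$ is a translation, so $\rho_\eps$ is itself affine. By the same lemma for $\Delta_2$, the map $\theta_\eps$ is a translation. Hence $\eps=0$, and the proof of Theorem~\ref{th:main} is complete.

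\section{Uniformly hyperbolic representations}\label{sec:unif}

The method also applies to some representations which do not extend to a Lie group of rank one. Let $\Gamma$ act properly, cocompactly and isometrically on a rank one symmetric space $X$ of noncompact type, and let $\Gamma\to\GL_d(\Z)$ be a homomorphism. Choose a continuous family of Euclidean norms $|\cdot|_x$ on $V^*$ with $|u|_{\gamma x}=|u\gamma|_x$, and put $|\cdot|=|\cdot|_o$. By cocompactness it satisfies \eqref{eq:norm}.

We call the homomorphism \emph{uniformly hyperbolic} if there is a continuous family of subspaces $E_\xi\subset V^*$ ($\xi\in\partial X$) such that $E_{\gamma\xi}=E_\xi\gamma^{-1}$, such that $V^*=E_\xi\oplus E_\eta$ for $\xi\ne\eta$, and such that, for some $\lambda>0$,
\begin{equation}\label{eq:contr}
|u|_y\le Ce^{-\lambda\dist(x,y)}|u|_x
\end{equation}
whenever $u\in E_\xi$ and $y$ lies on the ray from $x$ to $\xi$.

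\begin{theorem}\label{th:unif}
If $\Gamma\to\GL_d(\Z)$ is uniformly hyperbolic, then $\Gamma$ is affinely rigid.
\end{theorem}

\begin{proof}
When $X_0=X$, the proof of affine rigidity in \S\S\,\ref{sec:van}--\ref{sec:kam} uses only \eqref{eq:norm} and the conclusions of Proposition~\ref{prop:growth}. Indeed, we then have $q'=q$ in Lemma~\ref{lem:caps}, so \eqref{eq:lip} is not needed. We verify those conclusions for $\phi_u(\xi)=\dist(u,E_\xi)$.

Write $u=u_1+u_2$ with $u_1\in E_\xi$ and $u_2\in E_{-\xi}$, so that $|u_2|\ge\phi_u(\xi)$. Let $x=x(t,\xi)$. By cocompactness, the angle between $E_\xi$ and $E_{-\xi}$ at $x$ is bounded below. Together with \eqref{eq:contr} for the ray from $x$ to $-\xi$, this gives $|u|_x\ge C^{-1}e^{\lambda t}|u_2|$. This is (i).

Take $\Xi=\{\xi_0,-\xi_0\}$ for any $\xi_0$. We can choose $\xi(m)\in\Xi$ with $\phi_m(\xi(m))\ge C^{-1}|m|$, and then (ii) follows from (i). By \eqref{eq:equiv}, $\phi_m$ is at least $C_s^{-1}|m|$ at both points in (iii).

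For $u\ne0$ the function $\phi_u$ has at most one zero, so $\{\phi_u>0\}$ is path connected. The triples $(u,\xi,\eta)$ with $|u|=1$ and $\phi_u(\xi),\phi_u(\eta)\ge C_s^{-1}$ form a compact set. For each triple choose a path from $\xi$ to $\eta$ in $\{\phi_u>0\}$. After adding short arcs at its ends, it serves for all nearby triples with a common positive lower bound for $\phi_u$. By compactness we obtain (iii) with $\kappa=0$.
\end{proof}

Maximal representations of closed surface groups in $\Sp_{2k}(\R)$ are uniformly hyperbolic \cite{BILW}, and some of them have Zariski dense image contained in $\Sp_4(\Z)$ \cite{Au}. These are affinely rigid subgroups of infinite index in $\Sp_4(\Z)$.

\section{Examples of rigid actions}\label{sec:ex}

If $-1\in\Gamma$, then $H^1(\Gamma,V)=0$. In the first three examples, Corollary~\ref{cor:main} therefore gives local rigidity in the strict sense.

\smallskip\noindent
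\emph{Complex hyperbolic lattices.}
Let $\mathcal O$ be the ring of integers of an imaginary quadratic field, and let $n\ge2$. The action of $\pm\SU(n,1;\mathcal O)$ on $(\C/\mathcal O)^{n+1}$ is locally rigid. The same holds for the uniform lattices defined by Hermitian forms over larger CM fields, acting by restriction of scalars. In that case the definite conjugates of the form give an invariant foliation on whose leaves the whole group acts isometrically.

\smallskip\noindent
\emph{Bianchi groups.}
Let $\SL_2(\mathcal O)$ act on $(\C/\mathcal O)^2\cong\T^4$. A nontrivial transvection has no eigenvalue $1$, so there is no wall character. Since $\dim X=3$, the action is locally rigid, in contrast with that of $\SL_2(\Z)$ on $\T^2$.

\smallskip\noindent
\emph{Cocompact lattices in $\SL_2(\R)$.}
Let $\mathcal D$ be an order in an indefinite quaternion division algebra over $\Q$. Its group $\Gamma$ of units of norm one is a uniform lattice in $\SL_2(\R)$, and it acts on $(\mathcal D\otimes\R)/\mathcal D\cong\T^4$ by left multiplication. Again there is no wall character, and the action is locally rigid. A torsion-free subgroup $\Gamma'$ of finite index is a surface group, say of genus $g$. Up to smooth conjugacy, all small deformations of its action come from the space $H^1(\Gamma',\R^4)$, which has dimension $8g-8$.

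\smallskip\noindent
\emph{Lorentzian lattices and Coxeter groups.}
Let $\Lambda$ be an integral lattice of signature $(n,1)$ with $n\ge3$, and let $\Gamma$ have finite index in $\mathrm O(\Lambda)$. For $2\le k\le n-1$, the space $\bigwedge^k\R^{n,1}$ has no nonzero vector fixed by the identity component of $\SO(n-1,1)$. So the image of $\Gamma$ in $\GL(\bigwedge^k\Lambda)$ is affinely rigid. This applies to the Coxeter group of type $E_{10}$ and its root lattice, for $2\le k\le8$. For $k=1$ every character of positive square is a wall character, and the group is exceptional.

\section{Proof of Lemma \ref{lem:dioph}}\label{sec:dioph}

The group $G$ is defined over $\Q$, and our inner product has algebraic coefficients. Hence the sphere $\partial X\subset\gp$ and the function $(u,\xi)\mapsto\phi_u(\xi)^2$ are definable in the ordered field $\R$ with real algebraic parameters. Such parameters are themselves definable without parameters. The statement that $t$ is the least positive critical value of $\phi_u^2$ is a first order condition on $(u,t)$.

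By the Tarski--Seidenberg theorem, the graph of $\omega$ is therefore given by a Boolean combination of sign conditions on finitely many polynomials $f_i(u,t)$ with integer coefficients.

Fix a nonzero $m\in M$. The number $\omega(m)$ is a root of some $f_i(m,\cdot)$ which is not identically zero. Otherwise all the signs would be constant for $t$ near $\omega(m)$, and the fiber of the graph over $m$ would contain an interval.

The coefficients of $f_i(m,\cdot)$ are integers of absolute value at most $A=C|m|^{2\kappa}$, where $2\kappa$ bounds the degrees of the $f_i$. After division by a power of $t$, the constant term has absolute value at least $1$. So every nonzero root has absolute value at least $(1+A)^{-1}$. Since $\omega(m)>0$, the lemma follows.

\end{document}
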